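\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\renewcommand{\P}{\mathbf P}
\newcommand{\ko}{\mathcal O}
\newcommand{\ki}{\mathcal I}
\newcommand{\kj}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\mt}{mt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Prescribed singularities at prescribed points]{Hypersurfaces with
prescribed singularities at prescribed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
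Let $L$ be an ample divisor on a smooth projective variety $X$ of dimension
$n$, let $x_1,\dots,x_r$ be arbitrary distinct points of $X$, and let
$S_1,\dots,S_r$ be analytic types of isolated hypersurface singularities, with
sectional Milnor numbers $\mu^{(k)}(S_i)$. We prove that $|K_X+L|$ has an
irreducible member with exactly these singularities at exactly these points if
$L^k\cdot V\ge C_n(1+\sum_i\mu^{(k)}(S_i)\mt_{x_i}V)$ for all $k$ and all
$k$-dimensional subvarieties $V$. The constant depends only on $n$, and
inequalities of the same form are necessary. In particular, the least degree
of a hypersurface in $\P^n$ with given singularities at given points is
determined up to a factor depending only on $n$.
\end{abstract}

\maketitle

\section*{Introduction}

The ground field is $\C$, and $X$ is a smooth projective variety of dimension
$n\ge2$. Subvarieties are closed, reduced, irreducible and of positive
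dimension, and $\mt_xV$ is the multiplicity of $V$ at $x$. A \emph{singularity}
$S$ is the analytic type of an isolated singular point $\{f=0\}\subset(\C^n,0)$.
Following Teissier \cite{Te1}, we write $\mu^{(k)}(S)$ for the Milnor number of
its section by a general $k$-plane. Thus $\mu^{(1)}+1$ is the multiplicity and
$\mu^{(n)}=\mu$.

Which collections $S_1,\dots,S_r$ occur on a member of a given linear system?
For nodes on plane curves the answer goes back to Severi \cite{Se}. Greuel,
Lossen and Shustin \cite{GLS} found the first condition of the right order for
arbitrary topological types: an irreducible plane curve of degree $d$ exists if
$\sum\mu(S_i)\le d^2/392$. Shustin \cite{Sh} reached analytic types, with the
bound $(d^2-2d+3)/9$. He also conjectured that every isolated critical point
in $n$ variables is equivalent to a polynomial of degree at most
$a_n\mu^{1/n}$. Sufficient conditions on other surfaces are given in
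\cite{KT,Sh}, and for singularities of corank at most two in $\P^n$ in
\cite{SW}; see the survey \cite{GS}. All these constructions depend on the
freedom to move the singular points.

We give a criterion for all singularities, on all smooth projective varieties,
at all configurations of points. It resembles the Nakai--Moishezon criterion,
and it says that B\'ezout's theorem, applied on subvarieties, is the only
obstruction up to a constant.

\begin{theorem}\label{T1}
There is a constant $C_n$, depending only on $n$, with the following property.
Let $x_1,\dots,x_r\in X$ be distinct points and $S_1,\dots,S_r$ singularities.
\begin{enumerate}
\item[(i)] Let $L$ be an ample divisor such that
\begin{equation}\label{suff}
L^k\cdot V\ \ge\ C_n\Bigl(1+\sum_{i=1}^r\mu^{(k)}(S_i)\,\mt_{x_i}V\Bigr),
\qquad k=\dim V,
\end{equation}
for all subvarieties $V\subseteq X$. Then there is an irreducible
$D\in|K_X+L|$ which has type $S_i$ at $x_i$ for all $i$ and is smooth elsewhere.
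Moreover, $|K_X+L|$ induces a joint versal deformation of these singular points.
\item[(ii)] Let $A$ be a nef divisor such that $T_X(A)$ is nef. If a divisor $D$
has only isolated singularities and has type $S_i$ at $x_i$ for all $i$, then
\begin{equation}\label{nec}
(D+A)^k\cdot V\ \ge\ \sum_{i=1}^r\mu^{(k)}(S_i)\,\mt_{x_i}V,\qquad k=\dim V,
\end{equation}
for all subvarieties $V\subseteq X$.
\end{enumerate}
\end{theorem}

Suppose that $D\in|K_X+L|$ and that $L-K_X-A$ is nef. Then the left side of
\eqref{nec} is at most $2^kL^k\cdot V$. This is so for all sufficiently ample
$L$, and for all ample $L$ when $X$ is homogeneous, with $A=0$. The two
conditions then differ only by the constant and by the summand $1$. That
summand matters only for subvarieties missing all the $x_i$, and serves to
exclude base points. Our proof gives $C_n=2^{O(n^2)}$; we do not determine the
best constant.

\begin{theorem}\label{T2}
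For distinct points $x_1,\dots,x_r\in\P^n$ and singularities $S_1,\dots,S_r$,
$r\ge1$, put
$$\rho=\sup_{V\subseteq\P^n}
\Bigl(\frac1{\deg V}\sum_{i=1}^r\mu^{(\dim V)}(S_i)\,\mt_{x_i}V\Bigr)^{1/\dim V}.$$
An irreducible hypersurface of degree $d$ which has type $S_i$ at $x_i$ and is
smooth elsewhere exists if $d\ge2C_n\rho$, and does not exist if $d<\rho+1$.
\end{theorem}

Since $\mt_xV\le\deg V$, we always have
$$\rho\le\max_k\Bigl(\sum_i\mu^{(k)}(S_i)\Bigr)^{1/k},$$
with equality for collinear points. For $r=1$ one gets $\rho=\mu^{1/n}$, and the
hypersurface constructed in the proof gives the bound conjectured by Shustin.

When the positions are left open, the singularities interact only through the
sum of their Milnor numbers. For a nef divisor $L$, let $\varepsilon_k(L,x)$ be
the infimum of $L^k\cdot V/\mt_xV$ over the $k$-dimensional subvarieties through
$x$.

\begin{theorem}\label{T3}
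Let $L$ be ample, with $L^{\dim V}\cdot V\ge C_n$ for all subvarieties $V$.
Assume that for some $x\in X$
$$C_n\sum_{i=1}^r\mu(S_i)\le L^n,\qquad
C_n\max_i\mu^{(k)}(S_i)\le\varepsilon_k(L,x)\quad(1\le k<n).$$
Then $|K_X+L|$ has an irreducible member with exactly $r$ singular points, of
types $S_1,\dots,S_r$. Conversely, if a divisor $D$ has exactly these
singularities and $A$ is as in Theorem \ref{T1}, then the displayed inequalities
hold at a very general $x$, with $1$ in place of $C_n$ and $D+A$ in place of $L$.
\end{theorem}

\section{Strategy of the Proof}

As in \cite{GLS,Sh}, we force each singularity by a zero-dimensional scheme and
prove an $h^1$-vanishing theorem for a suitable embedding of these schemes.
The Horace method of \cite{GLS} and the Castelnuovo function used in \cite{Sh}
are applied there in the plane, and both arguments move the supports. The lower
bounds for Seshadri constants in \cite{EKL}, the comparison of successive minima
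with volumes in \cite{AI} and the exact values in \cite{OA} concern very general
points. Here the points are fixed, and the only freedom is the choice of local
coordinates at each of them.

{\it Step 1}. By coordinate changes, an arbitrary zero-dimensional scheme
degenerates into a weighted fat point. The weights are read off from the
lengths of its linear sections (Lemma \ref{compress}). We use Borel-fixed
degenerations, as in \cite{Ha}, and for Theorem \ref{T3} a collision along a
line, as in \cite{Hi}.

{\it Step 2}. We show that $L$ stays nef after these weighted points are
subtracted, provided the coordinates are generic (Proposition \ref{nef}). This
is the main step. A curve violating nefness depends on the coordinates, and so
may sweep out larger subvarieties. Moving such a curve is an idea from
\cite{Xu,EKL}, and Shustin \cite{Sh} moved it in the plane by changing
coordinates. The difficulty in higher dimension is that the swept subvarieties
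are themselves highly tangent to the coordinates, so that \eqref{suff} does not
control their contact with the weighted points.

To overcome this we introduce {\bf thin} subvarieties. Thinness passes from the
members of a family to the variety they sweep out (Lemma \ref{sweep}). For a
subvariety that does not move, it passes to more nearly equal weights
(Lemma \ref{rigid}). Starting from a curve, these two operations lead to a thin
subvariety for equal weights. There the coordinates play no role, and
\eqref{suff} is contradicted.

{\it Step 3}. Nefness gives $h^1$-vanishing by Demailly's method \cite{De}.
Finite determinacy and Bertini's theorems then produce the hypersurface.

\section{Zero-Dimensional Schemes, Shapes and Degenerations}

\begin{definition}
A {\bf shape} is a sequence $b=(b_1\le\dots\le b_n)$ of elements of
$\{1,2,4,8,\dots\}$. We put $b^{(k)}=b_1\cdots b_k$. Given local coordinates
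$y=(y_1,\dots,y_n)$ at a point, let $v_{b,y}$ be the monomial valuation with
$v_{b,y}(y_l)=1/b_l$, and put
$$\fq(b,y)=\langle y_1^{b_1},\dots,y_n^{b_n}\rangle .$$
We denote by $T(b,y,t)$ the zero-dimensional scheme with ideal
$\{v_{b,y}>t\}$.
\end{definition}

Let $Z\subset\C^n$ be a scheme supported at $0$. A {\bf copy} of $Z$ is its image
under a local biholomorphism. We write $\ell_k(Z)$ for the length of
$Z\cap\{y_{k+1}=\dots=y_n=0\}$. Limits are taken in the Hilbert scheme of
points, with the classical topology. Throughout, $M=3n^3$.

\begin{lemma}\label{compress}
Let $b$ be a shape, and let $Z_1,\dots,Z_r\subset\C^n$ be supported at $0$, with
$$\ell_k(Z_i)\le b^{(k)}\quad(k<n,\ 1\le i\le r),\qquad
\sum_i\ell_n(Z_i)\le b^{(n)}.$$
Then some subscheme of $T(b,y,M)$ is a limit of disjoint unions of copies of
$Z_1,\dots,Z_r$. If $r=1$, the copies can be taken with support $0$.
\end{lemma}

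\begin{proof}
The set of such limits is closed and invariant under the coordinate changes
used below. So we may pass repeatedly to orbit closures. A monomial is called
\emph{standard} for a monomial ideal if it does not belong to it.

{\it Step 1}. Let $r=1$. Order the monomials lexicographically by the exponents
of $y_n,y_{n-1},\dots,y_1$. Replace the ideal of $Z_1$ by the ideal $J$ of the
\emph{smallest} monomials of its elements. This is a limit under the diagonal
torus. It preserves each $\ell_k$, because monomials in $y_1,\dots,y_k$ are
smaller than all others.

Put $M_k=3(1^2+\dots+k^2)$. We shall arrange by induction on $k$ that
\begin{enumerate}
\item[$(*_k)$] $J$ is monomial, $\ell_j\le b^{(j)}$ for $j\ge k$, and
$v_{b,y}\le M_k$ on the standard monomials in $y_1,\dots,y_k$.
\end{enumerate}
Condition $(*_1)$ holds already, and $(*_n)$ is what we want, since $M_n\le M$.

{\it Step 2}. Assume $(*_{k-1})$, where $k\ge2$. For a power of two $s$, put
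$$\deg_sy_l=sb_k/b_l\quad(l<k),\qquad\deg_sy_k=1 .$$
Grade $\C[y]$ by $\deg_s$ together with the exponents of $y_{k+1},\dots,y_n$.
The homogeneous ideals with a given Hilbert function of finite sum form a
projective scheme. On it acts the connected solvable group generated by the
diagonal torus and the substitutions
$$y_l\mapsto y_l+\lambda_ly_k^{sb_k/b_l}\quad(l<k).$$
By Borel's theorem, every orbit closure contains a fixed point.

Choose a large power of two $s_0$ and put $J_{2s_0}=J$. For
$s=s_0,s_0/2,\dots,1$, let $J_s$ be a fixed point of the group belonging to $s$
in the orbit closure of $J_{2s}$. Each $J_s$ is monomial, and the $\ell_j$ with
$j\ge k$ do not change. For the rest of this step we consider only monomials in
$y_1,\dots,y_k$.

Let $y_k^{N_s}$ be the highest standard power of $y_k$ for $J_s$. If a monomial
of $\deg_s$-degree $t$ lies in $J_s$, the substitutions show that
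$y_k^t\in J_s$. Hence all monomials with $\deg_s\le N_s$ are standard. Their
number is at least the volume of the corresponding simplex, so
$$\frac{N_s^k\,b^{(k)}}{k!\,s^{k-1}b_k^k}\le\ell_k\le b^{(k)},
\qquad\text{and}\qquad N_s\le k\,s^{1-1/k}\,b_k .$$
The last inequality also holds for $s=2s_0$, if $s_0$ is large enough.

Let $H_s$ be the maximum of $\sum_{l<k}\alpha_l/b_l$ over the standard monomials
$y^\alpha$ of $J_s$. The ideals $J_s$ and $J_{2s}$ have the same Hilbert function
for $\deg_s$. Therefore every standard monomial $y^\alpha$ of $J_s$ satisfies
$$\sum_{l<k}\frac{\alpha_l}{b_l}+\frac{\alpha_k}{sb_k}
\ \le\ H_{2s}+\frac{N_{2s}}{sb_k}\ \le\ H_{2s}+2k\,(2s)^{-1/k}.$$
The right side bounds $H_s$, and for $s=1$ it bounds $v_{b,y}(y^\alpha)$. We have
$H_{2s_0}\le M_{k-1}$ and $2k\sum_{t\ge1}2^{-t/k}\le2k^2/\ln2<3k^2$. So $J_1$
satisfies $(*_k)$.

{\it Step 3}. Let $r>1$. Arrange $(*_{n-1})$ for each $Z_i$, and translate the
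resulting schemes to distinct points of the $y_n$-axis. The ideal of their
union has colength at most $b^{(n)}$. It contains all monomials in
$y_1,\dots,y_{n-1}$ with $v_{b,y}>M_{n-1}$. Its initial ideal for any term order
is a torus limit with the same two properties. Step 2 with $k=n$ uses nothing
else, and finishes the proof.
\end{proof}

\section{Thin Subvarieties}

In this section and the next, the ample divisor $L$ and the points
$x_1,\dots,x_r$ are fixed, and $L$ is trivialized near each $x_i$. A {\bf system}
$\fa=(\fa_i)$ is a collection of $\fm_{x_i}$-primary ideals
$\fa_i\subset\ko_{X,x_i}$. We regard it also as an ideal sheaf.

Let $V$ be a subvariety of dimension $k$, with normalization $\overline V$. For
$x_i\in V$, let $A_i(V)$ be the normalization of $\ko_{V,x_i}$. On the normalized
blow-up $\widetilde V$ of $V$ along $\fa$, write $\fa\ko_{\widetilde V}=\ko(-E)$
and $E=\sum c_PP$. The prime divisors $P$ are the {\bf Rees divisors} of
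$(V,\fa)$. Put
$$\nu_P=\ord_P/c_P,\qquad e_P=c_P\,(-E)^{k-1}\cdot P>0 .$$
These data depend only on the integral closure of $\fa\ko_V$. The $e_P$ with $P$
over $x_i$ add up to the Hilbert--Samuel multiplicity $e(\fa_i\ko_V)$, which we
take to be $0$ if $x_i\notin V$.

For a set $B$ of Rees divisors over $x_i$, put
$$e(B)=\sum_{P\in B}e_P,\qquad
F_B^t=\{f\in A_i(V)\mid\nu_P(f)\ge t\text{ for all }P\in B\}.$$
We write $F^t$ if $B$ consists of all Rees divisors over $x_i$. Error terms refer
to integers $m\to\infty$.

\begin{lemma}\label{length}
Let $B\sqcup G$ be a partition of the set of Rees divisors over $x_i$.
\begin{enumerate}
\item[(i)] $\dim F_G^m/F^m\le e(B)\,m^k/k!+o(m^k)$.
\item[(ii)] Let $\fc\subset A_i(V)$ be an $\ko_{V,x_i}$-submodule which, for
each $P\in B$, has an element with $\nu_P<m$. Then
$$\dim\fc/(\fc\cap F^{2m})\ge e(B)\,m^k/k!-o(m^k),$$
with an error term independent of $\fc$.
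\end{enumerate}
\end{lemma}

\begin{proof}
Put $E_B=\sum_{P\in B}c_PP$. Restriction embeds $Q_t=F^t/(F^t\cap F_B^{t+1})$ in
$H^0(E_B,\ko(-tE))$. Since $-E$ is ample over $V$, this is an isomorphism for
large $t$, and
$$\sum_{0\le t<m}\dim Q_t=e(B)\,m^k/k!+o(m^k).$$
For $t<m$, the quotient $(F_G^m\cap F^t)/(F_G^m\cap F^{t+1})$ embeds in $Q_t$.
This proves (i). Also, $Q_t$ embeds in $F_B^t/F_B^{t+1}$, so the displayed sum
is at most $\dim A_i(V)/F_B^m$.

For (ii), fix $h\ne0$ with $hA_i(V)\subset\ko_{V,x_i}$, and an integer $c$ with
$c\ge\nu_P(h)$ for all $P$. A general linear combination of the given elements
is an element $g\in\fc$ with $\nu_P(g)<m$ for all $P\in B$. Multiplication by
$gh$ maps $A_i(V)$ to $\fc/(\fc\cap F^{2m})$, and its kernel lies in $F_B^{m-c}$.
\end{proof}

\begin{definition}
For a set $G$ of Rees divisors of $(V,\fa)$, over any of the points, let
$$R_G^m(V,\fa)=\{s\in H^0(\overline V,mL)\mid\nu_P(s)\ge m
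\text{ for all }P\in G\}.$$
Let $\delta=(\delta_1,\dots,\delta_r)$ be positive numbers, and put
$\delta_P=\delta_i$ for $P$ over $x_i$. We call $V$ {\bf $\delta$-thin} for $\fa$
if, for every $G$,
$$\dim R_G^m(V,\fa)\ \le\ \frac{m^k}{k!}\sum_{P\notin G}\delta_Pe_P+o(m^k).$$
\end{definition}

\begin{lemma}\label{ends}
\begin{enumerate}
\item[(i)] A curve $\Gamma$ with $L\cdot\Gamma\le\sum_ie(\fa_i\ko_\Gamma)$ is
$(1,\dots,1)$-thin for $\fa$.
\item[(ii)] If $V$ is $\delta$-thin for $\fa$, then
$L^k\cdot V\le\sum_i\delta_i\,e(\fa_i\ko_V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $R^m_G$ is the space of sections of a line bundle on $\overline\Gamma$ of
degree at most $m\sum_{P\notin G}e_P$. For (ii), take $G=\emptyset$.
\end{proof}

\begin{lemma}\label{sweep}
Fix $\fa$, $\delta$ and $k$. Suppose that there are uncountably many
$k$-dimensional subvarieties $V$ with the following property: $V$ is
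$\delta$-thin for a system $\fb$, possibly depending on $V$, such that $\fa$ is
integral over $\fb^2$. Then some subvariety of dimension $k+1$ is $\delta$-thin
for $\fa$.
\end{lemma}

\begin{proof}
{\it Step 1}. The Hilbert scheme of $X$ has countably many components. So it
contains an irreducible variety $H$ of positive dimension in which the given
subvarieties are Zariski dense. Take a resolution of the universal family on
which $\fa$ becomes invertible. After shrinking $H$, we may assume that $H$ is
smooth and parametrizes subvarieties, and that the resolution is smooth over
$H$, with irreducible fibres birational to these subvarieties.

Choose one of the given subvarieties, $[V]\in H$, with its system $\fb$. Restrict
the resolved family to a smooth irreducible curve in $H$ through $[V]$. We get
a smooth variety $W$, and the closure $Y$ of its image in $X$ has dimension
$k+1$. After shrinking the curve, the fibre $W_0$ over $[V]$ is the divisor of a
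regular function $t$. The map $W\to Y$ factors through $\widetilde Y$, and
$W_0\to\overline V$ is proper and birational. We show that $Y$ is $\delta$-thin
for $\fa$.

{\it Step 2}. Let $f$ be a function or a section of $mL$ on $W$ with
$\ord_{W_0}f\ge p$. We write $[f]_p$ for the restriction of $f/t^p$ to $W_0$. If
$f\in H^0(\overline Y,mL)$, then $[f]_p\in H^0(\overline V,mL)$. If $x_i\in V$
and $f\in A_i(Y)$, then $[f]_p\in A_i(V)$.

Denote the filtrations of $(Y,\fa)$ and $(V,\fb)$ over $x_i$ by $F(Y)$ and
$F(V)$. Then
\begin{equation}\label{coef}
f\in F^m(Y),\ \ \ord_{W_0}f\ge p\quad\Longrightarrow\quad[f]_p\in F^{2m}(V).
\end{equation}
Indeed, $f$ is a local section of $\fa^m\ko_W$. So is $f/t^p$, because $W_0$ is
not a component of the divisor of $\fa\ko_W$. Hence every valuation $\nu$ of
$\C(V)$ centred at $x_i$ satisfies $\nu([f]_p)\ge m\nu(\fa_i)\ge2m\nu(\fb_i)$.

{\it Step 3}. Let $G$ be a set of Rees divisors of $(Y,\fa)$. Let $G_i$ be its
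part over $x_i$, and let $B_i$ consist of the other Rees divisors over $x_i$.
For $x_i\in V$ and $p\ge0$, put
$$\fc_{i,p}=\{[f]_p\mid f\in F^m_{G_i}(Y),\ \ord_{W_0}f\ge p\},\qquad
l_{i,p}=\dim\fc_{i,p}/(\fc_{i,p}\cap F^{2m}(V)).$$
Each $\fc_{i,p}$ is an $\ko_{V,x_i}$-submodule of $A_i(V)$.

For every $p$, lift a basis of $\fc_{i,p}/(\fc_{i,p}\cap F^{2m}(V))$ to
$F^m_{G_i}(Y)$. Taken together, these lifts are independent modulo $F^m(Y)$: apply
\eqref{coef} to a linear relation, with the least $p$ occurring in it. By Lemma
\ref{length}(i),
\begin{equation}\label{sum}
\sum_pl_{i,p}\ \le\ \dim F^m_{G_i}(Y)/F^m(Y)\ \le\
e(B_i)\frac{m^{k+1}}{(k+1)!}+o(m^{k+1}).
\end{equation}

{\it Step 4}. Filter $R_G^m(Y,\fa)$ by $\ord_{W_0}$. The $p$-th quotient is a
subspace $R_p\subset H^0(\overline V,mL)$ whose germs at $x_i$ lie in
$\fc_{i,p}$. Let $G(p)$ be the set of Rees divisors $P$ of $(V,\fb)$ such that
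$\nu_P\ge m$ on $\fc_{i,p}$, where $x_i$ is the point under $P$. Then
$R_p\subset R^m_{G(p)}(V,\fb)$. The thinness of $V$ and Lemma \ref{length}(ii)
give
$$\dim R_p\ \le\ \frac{m^k}{k!}\sum_{P\notin G(p)}\delta_Pe_P+o(m^k)
\ \le\ \sum_{x_i\in V}\delta_i\,l_{i,p}+o(m^k).$$
The errors are uniform in $p$, since there are only finitely many possible sets
$G(p)$. Moreover, $R_p\ne0$ only for $p=O(m)$, as one sees by taking degrees on
a smooth projective completion of $W$. Summing over $p$ and using \eqref{sum},
we obtain
\[\dim R^m_G(Y,\fa)\le\frac{m^{k+1}}{(k+1)!}\sum_i\delta_i\,e(B_i)+o(m^{k+1}).
\qedhere\]
\end{proof}

We turn to subvarieties that do not move.

\begin{definition}
The {\bf $k$-flattening} of a shape $b$ is the shape $b'$ with
$$b'_l=\min(2b_l,b_k)\quad(l\le k),\qquad b'_l=\max(b_l/2,b_k)\quad(l\ge k).$$
Let $u=(u_1,\dots,u_n)$ be local coordinates. Given constants $c_{lj}$
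$(l\le j)$, with $c_{ll}\ne0$, and $\lambda_l$ $(l<k)$, define coordinates $z$ and
$y$ by
\begin{equation}\label{change}
z_l=\sum_{j\ge l}c_{lj}\,u_j^{b'_j/b'_l},\qquad
y_l=\begin{cases}z_l+\lambda_l\,z_k^{b'_k/b'_l},&l<k,\\ z_l,&l\ge k.\end{cases}
\end{equation}
\end{definition}

These substitutions and their inverses are homogeneous for the weights $1/b'_l$.
So $\fq(b',u)$, $\fq(b',z)$ and $\fq(b',y)$ have the same integral closure.

From now on we have a shape $b_i=(b_{i1},\dots,b_{in})$ and coordinates at each
point $x_i$. We write $\fq(b,y)$ for the resulting system. Flattening and
\eqref{change} are performed at all points, with separate constants at each.

\begin{lemma}\label{rigid}
Let $X$, $L$, the points $x_i$, the algebraic local coordinates $u$ and a
$k$-dimensional subvariety $V$ be defined over an algebraically closed field
$K\subset\C$. Let $b'$ be the $k$-flattening of $b$. Let $y$ be given by
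\eqref{change}, with constants algebraically independent over $K$. If $V$ is
$\delta$-thin for $\fq(b,y)$, then it is $\delta'$-thin for $\fq(b',u)$, where
$$\delta'_i\,{b'_i}^{(k)}=\delta_i\,b_i^{(k)}.$$
\end{lemma}

\begin{proof}
In Steps 1--3 we work at one point $x=x_i\in V$ and omit the index $i$. Write
$\fq=\fq(b,y)$ and $\fq'=\fq(b',u)$.

{\it Step 1}. We claim that $\langle z_1^{b'_1},\dots,z_k^{b'_k}\rangle\ko_V$ has
the same integral closure as $\fq'\ko_V$, and that
$\langle y_1^{b_1},\dots,y_k^{b_k}\rangle\ko_V$ has the same integral closure as
$\fq\ko_V$.

Let $w=v_{b',u}$. The $w$-initial forms of the ideal of $V$ define a weighted cone
in $\C^n$, of dimension $k$ and defined over $K$. Cut it successively by
$z_k,z_{k-1},\dots,z_1$. The form $z_l$ is a generic member of a linear system
whose base locus $\{u_l=\dots=u_n=0\}$ has dimension $l-1$. So the dimension is
at most $l-1$ after the cut by $z_l$, and only the origin remains at the end.
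Hence, for some $p$ and every $j$, there is a relation on $V$ of the form
$$u_j^p=\sum_{l\le k}z_lh_l+h,\qquad
w(h_l)\ge\frac p{b'_j}-\frac1{b'_l},\quad w(h)>\frac p{b'_j},$$
with $h_l,h\in\ko_{X,x}$.

Let $\nu$ be a discrete valuation of $\C(V)$ centred at $x$, and put
$\tau=\nu(\fq')=\min_jb'_j\nu(u_j)$. Then $\nu\ge\tau w$ on $\ko_{X,x}$. If
$b'_l\nu(z_l)>\tau$ for all $l\le k$, the relations give $b'_j\nu(u_j)>\tau$ for
all $j$, which is absurd. Thus
$$\tau=\min_{l\le k}b'_l\nu(z_l)=\min_{l\le k}b'_l\nu(y_l)
\ge\min_{l\le k}b_l\nu(y_l).$$
For $j>k$ we have $b_j\nu(y_j)\ge b'_j\nu(z_j)\ge\tau$. Both claims follow by the
valuative criterion for integral dependence.

{\it Step 2}. Let $R=\C[[z_1,\dots,z_k]]=\C[[y_1,\dots,y_k]]$. The completion
$\widehat A$ of $A_i(V)$ is a finite torsion-free $R$-algebra. On $R$, let $v'$ be
the monomial valuation in $z$ with weights $1/b'_l$, and let $v$ be the monomial
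valuation in $y$ with weights $1/b_l$.

The ideal $\langle y_1^{b_1},\dots,y_k^{b_k}\rangle\subset R$ has multiplicity
$b^{(k)}$ and a single Rees divisor, with normalized valuation $v$. By Step 1,
the normalized blow-up of $\fq\widehat A$ is finite over that of this ideal. So
the valuations $\nu_P$ of $(V,\fq)$ over $x$ are exactly the extensions of $v$ to
the total ring of fractions of $\widehat A$. The projection formula gives
$$e_P=d_P\,b^{(k)},$$
where $d_P$ is the ramification index times the residue degree. In the same way,
the Rees divisors $P'$ of $(V,\fq')$ over $x$ correspond to the extensions of
$v'$, and $e_{P'}=d_{P'}\,{b'}^{(k)}$.

For $0\ne g\in A_i(V)$, let $\chi_g\in R[T]$ be the characteristic polynomial of
multiplication by $g$. The Newton polygon of $\chi_g$ with respect to $v$ gives
the valuations of its roots. They are the numbers $\nu_P(g)$, each counted $d_P$
times. The analogous statement holds for $v'$.

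{\it Step 3}. If $g$ is defined over $K$, these two Newton polygons coincide.
Indeed, a nonzero coefficient $\sigma$ of $\chi_g$ is a power series in
$z_1,\dots,z_k$ over $K(c_{lj})$. The valuation $v'$ is also monomial in $y$, with
weights $1/b'_l\le1/b_l$. Hence $v(\sigma)\ge v'(\sigma)$.

Let $\sigma_0(z)$ be the $v'$-initial form of $\sigma$. The restriction of
$\sigma$ to $y_1=\dots=y_{k-1}=0$ is
$$\sigma_0(-\lambda_1,\dots,-\lambda_{k-1},1)\;y_k^{\,b'_kv'(\sigma)}
+\text{higher terms}.$$
The displayed coefficient is nonzero, since the $\lambda_l$ are algebraically
independent over $K(c_{lj})$. As $b_k=b'_k$, we get $v(\sigma)\le v'(\sigma)$.

{\it Step 4}. Let $G'$ be a set of Rees divisors of $(V,\fq')$, with part $G'_i$
over $x_i$. Let $G_i$ consist of those Rees divisors $P$ of $(V,\fq)$ over $x_i$
for which $\nu_P\ge m$ on $F^m_{G'_i}$ for all $m$. Put $G=\bigcup G_i$. Then
$$R^m_{G'}(V,\fq')\subset R^m_G(V,\fq)\quad\text{for all }m.$$

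Fix $i$. Taking powers, we find a single $m$ such that, for every $P\notin G_i$
over $x_i$, the ideal $F^m_{G'_i}$ has an element with $\nu_P<m$. This ideal is
defined over the infinite field $K$. A general $K$-linear combination $g$ of
generators defined over $K$ satisfies $\nu_P(g)<m$ for all such $P$. Count the
roots of $\chi_g$ of valuation less than $m$. Steps 2 and 3 give, over $x_i$,
$$\sum_{P\notin G_i}d_P\le\sum_{P'\notin G'_i}d_{P'},
\qquad\text{that is,}\qquad
\delta_i\sum_{P\notin G_i}e_P\le\delta'_i\sum_{P'\notin G'_i}e_{P'}.$$
So the thinness inequality for $G$ implies the one for $G'$.
\end{proof}

\section{$h^1$-Vanishing Criterion for Schemes with Fixed Support}

\begin{proposition}\label{nef}
Let $a_1,\dots,a_r$ be shapes such that
\begin{equation}\label{hyp}
L^k\cdot V>8^{k^2}\sum_ia_i^{(k)}\mt_{x_i}V,\qquad k=\dim V,
\end{equation}
for all subvarieties $V$. Then there are local coordinates $y$ at the points $x_i$
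with the following property. If $\pi$ is the blow-up of $\fq(a,y)$ and
$\fq(a,y)\ko=\ko(-E)$, then $\pi^*L-E$ is nef.
\end{proposition}

\begin{proof}
{\it Step 1}. Fix algebraic reference coordinates at the points $x_i$. Choose a
countable algebraically closed field $K_0$ over which they, $X$, $L$ and the
points are defined. Put $N=\max_ia_{in}$.

All shapes below satisfy $b_{in}/b_{i1}\le N$. For such shapes the integral
closure of $\fq(b,y)$ depends only on the $N$-jets of $y$, since at $x_i$ it
contains $\fm_{x_i}^{b_{in}}$. We use coordinates that are polynomials in the
reference coordinates. We call them \emph{generic} if their coefficients of
degrees $1,\dots,N$, at all points together, are algebraically independent over
$K_0$. Consider the statement
\begin{enumerate}
\item[] $\Theta(k,b,\delta)$: for generic $y$, some $k$-dimensional subvariety is
$\delta$-thin for $\fq(b,y)$.
\end{enumerate}
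The group $\Aut(\C/K_0)$ acts transitively on the $N$-jets of generic
coordinates, and its action preserves thinness. So $\Theta(k,b,\delta)$ holds for
all generic $y$ as soon as it holds for one.

Suppose that the proposition fails. Since $-E$ is $\pi$-ample, for generic $y$
there is a curve $\Gamma\subset X$ with
$L\cdot\Gamma<\sum_ie(\fq(a,y)_i\ko_\Gamma)$. By Lemma \ref{ends}(i),
$\Theta(1,a,(1,\dots,1))$ holds.

{\it Step 2}. With $b'$ and $\delta'$ as in Lemma \ref{rigid}, we show that
\begin{equation}\label{dich}
\Theta(k,b,\delta)\quad\Longrightarrow\quad
\Theta(k,b',\delta')\ \text{ or }\ \Theta(k+1,4b',\delta).
\end{equation}
Take generic coordinates $u$. Let $K$ be the algebraic closure of the field
generated over $K_0$ by their coefficients. Define $y$ by \eqref{change}, with
constants $c,\lambda$ algebraically independent over $K$. This substitution is an
automorphism of the space of $N$-jets of coordinates, defined over
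$K_0(c,\lambda)$. So $y$ is generic, and there is a $k$-dimensional $V$ which is
$\delta$-thin for $\fq(b,y)$.

If $V$ is defined over $K$, Lemma \ref{rigid} gives $\Theta(k,b',\delta')$.

Otherwise $V$ has uncountably many conjugates $V^\sigma$, where
$\sigma\in\Aut(\C/K)$. Each $V^\sigma$ is $\delta$-thin for $\fq(b,y^\sigma)$.
The coordinates $y^\sigma$ arise from the same $u$ by a substitution
\eqref{change}. Hence $\fq(4b',u)$ and $\fq(4b',y^\sigma)$ have the same integral
closure. Since $4b'_{il}\ge2b_{il}$ for all $i$ and $l$, the system $\fq(4b',u)$ is
integral over $\fq(b,y^\sigma)^2$. Lemma \ref{sweep} gives
$\Theta(k+1,4b',\delta)$.

{\it Step 3}. Apply \eqref{dich} repeatedly, starting from
$\Theta(1,a,(1,\dots,1))$. At every stage,
\begin{equation}\label{inv}
b_{il}\le4^{k-1}a_{il}\quad(l>k),\qquad
\delta_i\,b_i^{(k)}\le8^{k^2}a_i^{(k)} .
\end{equation}
This is clear at the start, and the first alternative preserves it. For the
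second alternative, $4b'_{il}\le4^ka_{il}$ when $l>k$, and
$$\delta_i\,(4b'_i)^{(k+1)}\le4^{k+1}2^{k-1}\,\delta_i\,b_i^{(k)}\,b_{i,k+1}
\le2^{5k-1}8^{k^2}a_i^{(k+1)}\le8^{(k+1)^2}a_i^{(k+1)}.$$

The second alternative occurs at most $n-1$ times. Finitely many
$k$-flattenings make any shape constant. So we reach a true statement
$\Theta(k,b,\delta)$ with $b_{i1}=\dots=b_{in}$ for all $i$. Then $\fq(b,y)_i$ has
integral closure $\fm_{x_i}^{b_{i1}}$. By Lemma \ref{ends}(ii) and \eqref{inv},
some $k$-dimensional $V$ satisfies
$$L^k\cdot V\le\sum_i\delta_i\,b_i^{(k)}\mt_{x_i}V
\le8^{k^2}\sum_ia_i^{(k)}\mt_{x_i}V .$$
This contradicts \eqref{hyp}.
\end{proof}

Call a zero-dimensional scheme $Z\subset X$ {\bf regular} if
$h^1(\ki_Z(K_X+L))=0$. By Kodaira vanishing, this means that $H^0(K_X+L)$ maps
onto $H^0(\ko_Z)$. Regularity is open in the Hilbert scheme and is inherited by
subschemes.

Let $q$ be the least power of two with $q\ge2(M+n+2)$, and put
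$$C=2\cdot8^{n^2}q^n,\qquad C_n=2\cdot6^n\,C.$$

\begin{proposition}\label{vanish}
Let $b_1,\dots,b_r$ be shapes, $r\ge1$, such that
\begin{equation}\label{hyp2}
L^k\cdot V\ge C\Bigl(1+\sum_ib_i^{(k)}\mt_{x_i}V\Bigr),\qquad k=\dim V,
\end{equation}
for all subvarieties $V$. Then there are coordinates $y_i$ at the points $x_i$ with
the following property. If a sequence of schemes converges to a subscheme of
$\bigcup_iT(b_i,y_i,M)$, then all but finitely many of its members $Z$ satisfy:
\begin{enumerate}
\item[(i)] $Z$ is regular;
\item[(ii)] $|\ki_Z(K_X+L)|$ has no base points outside $Z$;
\item[(iii)] $|\ki_Z(K_X+L)|$ separates the points of some nonempty open set, in
the classical topology.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1}. The shapes $a_i=qb_i$ satisfy \eqref{hyp}. Take the coordinates of
Proposition \ref{nef}, and put $\fq=\fq(a,y)$ and $T=\bigcup_iT(b_i,y_i,M+2)$.

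The valuation $v_{b_i,y_i}$ takes the value $q$ on $\fq_i$, and its log
discrepancy is $\sum_l1/b_{il}\le n$. So it exceeds $q/2-n\ge M+2$ on the
multiplier ideal $\kj(\fq^{1/2})$. Thus $\kj(\fq^{1/2})\subset\ki_T$.

Let $B$ be zero, or an effective $\Q$-divisor numerically equivalent to $L/4$. On
a log resolution of $\fq$ and $B$, the divisor $\pi^*(L-B)-E/2$ is nef and big.
The Kawamata--Viehweg--Nadel vanishing theorem \cite[\S9.4]{La} gives
\begin{equation}\label{nadel}
H^1\bigl(X,\ko(K_X+L)\otimes\kj(B\cdot\fq^{1/2})\bigr)=0 .
\end{equation}
With $B=0$, this shows that $T$ is regular.

{\it Step 2}. Let $p\notin\{x_1,\dots,x_r\}$. We use the theorem of Angehrn and Siu
\cite{AS} in the form \cite[Theorem 6.4]{Ko}: if an ample $\Q$-divisor $N$
satisfies $N^k\cdot V>\binom{n+1}2^k$ for all $k$ and all $k$-dimensional $V\ni p$,
then there is an effective $\Q$-divisor $B\equiv N$ such that $p$ is an isolated
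point of the zero locus of $\kj(B)$.

By \eqref{hyp2}, this applies to $N=L/4$. The zero scheme of
$\kj(B\cdot\fq^{1/2})$ contains $T$ and has $p$ as an isolated point. By
\eqref{nadel}, some section of $K_X+L$ vanishes on $T$ and not at $p$. Hence
$T\cup\{p\}$ is regular.

{\it Step 3}. Let $Z_s\to Z^0\subset\bigcup_iT(b_i,y_i,M)$. Then (i) follows from
openness. Each coordinate has weight at most $1$, so at $x_i$ we have
$\ki_T\subset\fm_{x_i}^2\ki_{Z^0}$. Thus, if $Z'\supset Z^0$ is longer than $Z^0$
by at most two, its components at the points $x_i$ lie in $T$.

If (ii) fails for infinitely many $s$, choose points $p_s\notin Z_s$ such that
$Z_s\cup\{p_s\}$ is not regular. If (iii) fails for infinitely many $s$, choose
distinct $p_s,p'_s\notin Z_s$, tending to $x_1$, such that $Z_s\cup\{p_s,p'_s\}$ is
not regular. In either case a subsequence converges to a scheme $Z'\supset Z^0$
which is not regular. But $Z'$ lies in $T$ or in some $T\cup\{p\}$, a
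contradiction.
\end{proof}

Together with Lemma \ref{compress}, this is a vanishing criterion for arbitrary
schemes. If $\ell_k(Z_i)\le b_i^{(k)}$ for all $i$ and $k$, and \eqref{hyp2} holds,
then the $Z_i$ have copies at the points $x_i$ whose union is regular.

\section{Existence of Hypersurfaces with Prescribed Singular Points}

For a singularity $S=\{f=0\}$, let $J(f)$ be the Jacobian ideal, and let $Z(f)$ be
the scheme with ideal $J(f)^3$. The copies of $Z(f)$ are the schemes
$Z(f\circ\varphi)$, where $\varphi$ is a local biholomorphism.

We need two results of Teissier. First, $f$ is integral over $J(f)$, and
$\mu^{(k)}(S)=e(J(f)\ko_H)$ for a general $k$-plane $H$ \cite{Te1}. Second, the
sequence $\mu^{(0)}=1,\mu^{(1)},\dots,\mu^{(n)}$ is log-convex \cite{Te2}.

\begin{lemma}\label{shape}
\begin{enumerate}
\item[(i)] In general linear coordinates, $\ell_k(Z(f))\le3^k\mu^{(k)}(S)$ for all
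$k$.
\item[(ii)] For a log-convex sequence of positive integers $e_0=1,e_1,\dots,e_n$,
there is a shape $b$ with $3^ke_k\le b^{(k)}\le6^ke_k$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a general $k$-plane $H$, the ideal $J(f)^3\ko_H$ contains $J(f|_H)^3$. Since
$J(f|_H)$ is a complete intersection of colength $\mu^{(k)}$, its cube has colength
$\binom{k+2}2\mu^{(k)}\le3^k\mu^{(k)}$. For (ii), let $b_l$ be the least power of
two with $b_l\ge3e_l/e_{l-1}$.
\end{proof}

\begin{lemma}\label{exist}
Let $f_1,\dots,f_r$ be equations of singularities at distinct points of $X$.
Assume that $Z=\bigcup Z(f_i)$ satisfies (i)--(iii) of Proposition \ref{vanish}.
Then $|K_X+L|$ has an irreducible member which is smooth outside $Z$ and whose
local equations, in given trivializations, are right equivalent to the $f_i$.
The system $|K_X+L|$ induces a joint versal deformation of these singular
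points.
\end{lemma}

\begin{proof}
By (i), there is a section $F$ with $F\equiv f_i$ modulo $J(f_i)^3$ for all $i$.
Consider the linear system spanned by $F$ and $H^0(\ki_Z(K_X+L))$. By (ii), its
base points lie in $Z$. By (iii), it is not composed with a pencil. Bertini's
theorems show that, for general $G\in H^0(\ki_Z(K_X+L))$, the divisor of $F+G$ is
irreducible and smooth outside $Z$.

Its local equations have the form $f+g$, with $f=f_i$ and $g\in\fm J(f)^2$. Such
a germ is right equivalent to $f$ by Tougeron's lemma \cite{To}, whose proof is
short. Write
$$g=\nabla f^{\,t}\,Q(u)\,\nabla f,\qquad
f(u+\xi)=f(u)+\nabla f^{\,t}\xi+\xi^tH(u,\xi)\,\xi,$$
with matrices $Q$ and $H$, where $Q(0)=0$. The implicit function theorem gives a
matrix $U(u)$ with $U(0)=0$ and $U+U^tH(u,U\nabla f)\,U=Q$. Then
$u\mapsto u+U\nabla f$ is a coordinate change taking $f$ to $f+g$.

Finally, $H^0(K_X+L)$ maps onto the sum of the Tjurina algebras, because that sum
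is a quotient of $\ko_Z$. This is versality.
\end{proof}

\section{Proof of Theorems 1, 2 and 3}

\begin{lemma}\label{lower}
Let $f$ define the singularity $S$ at $x\in X$, and put
$\fa=\langle f\rangle+J(f)$. For a $k$-dimensional subvariety $V\ni x$,
$$e(\fa\ko_V)\ge\mu^{(k)}(S)\,\mt_xV .$$
\end{lemma}

\begin{proof}
Choose $g_1,\dots,g_k\in\fa$ generating a reduction of $\fa\ko_{V,x}$. They define
a complete intersection germ $Y$ of codimension $k$ which meets $V$ only at $x$.
By \cite[Corollary 12.4]{Fu},
$$e(\fa\ko_V)=(Y\cdot V)_x\ge\mt_xY\cdot\mt_xV .$$
For a general $k$-plane $H$, we have
$\mt_xY=(Y\cdot H)_x\ge e(\fa\ko_H)=\mu^{(k)}(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(i) Apply Lemma \ref{shape}(ii) to the sequences $\mu^{(k)}(S_i)$ to get shapes
$b_i$. Then \eqref{suff} implies \eqref{hyp2}. Let $y_i$ be the coordinates of
Proposition \ref{vanish}, and let $f_i$ be an equation of $S_i$. By Lemmas
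\ref{shape}(i) and \ref{compress}, there are copies of $Z(f_i)$, supported at
$x_i$, which converge to a subscheme of $T(b_i,y_i,M)$. Proposition \ref{vanish}
and Lemma \ref{exist} now give $D$.

(ii) Let $\mathcal D$ be the bundle of differential operators of order at most
one on $\ko(D)$. It is an extension of $T_X$ by $\ko_X$, so $\mathcal D(A)$ is nef
\cite[Theorem 6.2.12]{La}. Applying the operators to the equation of $D$ gives a
surjection $\mathcal D(A)\to\fa\otimes\ko(D+A)$. Here $\fa$ is locally
$\langle f\rangle+J(f)$, where $f$ is a local equation of $D$.

On the blow-up $\pi$ of $\fa$, the line bundle of $\pi^*(D+A)-E$ is a quotient of a
nef bundle, hence nef. Its $k$-th power has nonnegative degree on the strict
transform of $V$. This says that
$$(D+A)^k\cdot V\ge\sum_xe(\fa\ko_{V,x}),$$
and Lemma \ref{lower} gives \eqref{nec}. The case $k=1$ also shows that $D+A$ is
nef.
\end{proof}

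\begin{proof}[Proof of Theorem \ref{T2}]
Note that $\rho\ge1$. If $d\ge2C_n\rho$, then $L=\ko(d+n+1)$ satisfies
\eqref{suff}, and $K_X+L=\ko(d)$. Conversely, the partial derivatives of a form of
degree $d$ generate $\fa(d-1)$. So the preceding argument gives \eqref{nec} with
$\ko(d-1)$ in place of $D+A$, which means $d-1\ge\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $e_k=\max_i\mu^{(k)}(S_i)$ for $k<n$, and $e_n=\sum_i\mu(S_i)$. This sequence
is log-convex. Let $b$ be the shape given by Lemma \ref{shape}(ii). The
hypotheses imply \eqref{hyp2} for the single point $x$ and the shape $b$. Let $y$
be the coordinates of Proposition \ref{vanish}. By Lemmas \ref{shape}(i) and
\ref{compress}, disjoint unions of copies of $Z(f_1),\dots,Z(f_r)$ converge to a
subscheme of $T(b,y,M)$. Proposition \ref{vanish} and Lemma \ref{exist} give the
hypersurface.

Conversely, let $D$ have type $S_i$ at $x_i$. The inequality for $\sum\mu(S_i)$ is
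\eqref{nec} with $V=X$. Let $x$ be very general, and let $V\ni x$ have dimension
$k$. The pair $(V,x)$ moves in a family of pointed $k$-cycles whose marked points
dominate $X$, with multiplicity at least $\mt_xV$ at the marked point. Specialize
the marked point to $x_i$. We get an effective cycle, numerically equivalent to
$V$, with multiplicity at least $\mt_xV$ at $x_i$. Applying \eqref{nec} to its
components gives $(D+A)^k\cdot V\ge\mu^{(k)}(S_i)\,\mt_xV$.
\end{proof}

\end{document}
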